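# An obstruction to nonnegative sectional curvature on quotient spaces

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

A basic question of global Riemannian geometry is which closed manifolds carry a metric of nonnegative sectional curvature. The known necessary conditions are of two kinds. Those of the first kind already follow from nonnegative Ricci or scalar curvature. They include the index theoretic obstructions and the consequences of the splitting theorem ([CG1], [Wi], [BK1]). Those of the second kind already follow from almost nonnegative sectional curvature. They include Gromov's bound for the Betti numbers and various restrictions on the fundamental group ([Gr], [FY], [KPT], [Wie]). Neither of the two weaker conditions suffices on its own, as the examples in [SY] and the nilmanifolds show.

It is therefore natural to impose both at once. Following [ST], a closed manifold $M$ is said to admit *nonnegative Ricci and almost nonnegative sectional curvature* if it has metrics $g_\varepsilon$, $\varepsilon>0$, with

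$$Ric(M,g_\varepsilon)\geq 0\qquad\text{and}\qquad Sec(M,g_\varepsilon)\cdot diam(M,g_\varepsilon)^2>-\varepsilon .$$

The definition for positive Ricci curvature is analogous. Schwachhöfer and Tuschmann [ST] constructed such metrics on all free quotients of closed cohomogeneity one manifolds. They also pointed out that nothing was known to prevent a manifold with positive Ricci and almost nonnegative sectional curvature from being nonnegatively curved. To our knowledge, the same has been true for nonnegative Ricci curvature. The obstruction in [GVWZ], for instance, concerns only metrics invariant under a prescribed group.

In this article we give an obstruction which is of neither kind, and deduce that the two conditions together do not imply nonnegative sectional curvature.

**Theorem A** *In every sufficiently large dimension there is a closed orientable manifold $M$ with the following properties.*

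1. *$M$ admits metrics of nonnegative Ricci and almost nonnegative sectional curvature, and these have positive scalar curvature.*
2. *A double cover of $M$ is diffeomorphic to the product of $S^2\times S^2\times S^3$ with a flat manifold, and hence admits nonnegative sectional curvature.*
3. *No closed manifold homotopy equivalent to $M$ admits a metric of nonnegative sectional curvature.*

Fixed point sets of isometries are totally geodesic, so they inherit nonnegative sectional curvature. They need not inherit nonnegative Ricci curvature. Belegradek [Be] used fixed point sets to exclude *invariant* metrics of nonnegative sectional curvature. We shall show that the homotopy type of a suitable quotient space forces an isometric involution to exist, for *every* nonnegatively curved metric, on the compact factor of the universal cover. It also determines the cohomology of the fixed point set.

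Throughout, cohomology has coefficients in $\mathbb Z_2$, and $b(X):=\dim H^*(X)$. A smooth involution $\tau$ of a closed manifold $N$ is called *maximal* if $b(N^\tau)=b(N)$. Let

$$\Gamma_k:=\langle s_1,\ldots,s_k\mid s_is_js_i^{-1}=s_j^{-1}\text{ for }i<j\rangle .$$

Given a closed flat manifold $\mathbb R^d/\Pi$ and a homomorphism $w:\Pi\to\mathbb Z_2$, we say that $(\Pi,w)$ has *depth at least $k$* if $\Pi$ contains a copy of $\Gamma_k$ with $w(s_i)\neq 0$ for all $i$. Such pairs exist for every $k$ (cf. section 3). We let $\gamma\in\Pi$ act on $N$ by $\tau^{w(\gamma)}$.

**Theorem B** *Let $\tau$ be a maximal involution of a closed simply connected manifold $N$, and let $(\Pi,w)$ have depth at least $k$, where $k$ is sufficiently large in terms of $\dim N$ and $b(N)$. Suppose that $(N\times\mathbb R^d)/\Pi$ is homotopy equivalent to a closed manifold of nonnegative sectional curvature. Then the cohomology of each component of $N^\tau$ is isomorphic, as an algebra over the Steenrod algebra, to that of a closed manifold of nonnegative sectional curvature.*

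For Theorem A we apply this to an involution of $S^2\times S^2\times S^3$ whose fixed point set is a nilmanifold.

The same example bears on the converse of the soul theorem. The obstructions in [OW], [BK1] and [BK2] do not apply to vector bundles which become trivial in a finite cover. In contrast, we have:

**Theorem C** *There is a vector bundle of rank four over a closed nonnegatively curved manifold which becomes trivial in a double cover, whose sphere bundle admits nonnegative Ricci curvature, and whose total space has no complete metric of nonnegative sectional curvature.*

Our proof depends on the splitting theorem, and the manifolds in Theorem A have infinite fundamental group. Thus we do not settle the question of [ST] for manifolds of *positive* Ricci curvature. We can, however, answer it for quotients by almost free actions, where the argument is much simpler.

**Theorem D** *There is a closed $15$-dimensional orbifold with trivial orbifold fundamental group which admits metrics of positive Ricci and almost nonnegative sectional curvature, but no metric of nonnegative sectional curvature.*

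The paper is organized as follows. In section 2 we construct the involution and its invariant metrics. In section 3 we show by means of Ramsey's theorem that every cohomology class of $\Gamma_k$ restricts on a large subgroup to zero or to a power of $w$. Section 4 contains a similar statement for homomorphisms from $\Gamma_k$ to compact Lie groups. These two results are combined in section 5 to prove Theorem B. Theorems A, C and D are proved in section 6.

## 2 An involution whose fixed point set is a nilmanifold

We begin with the familiar effect of shrinking the fibers of a sphere bundle. The statement on Ricci curvature goes back to [Po] and [Na], and the one on sectional curvature to [FY].

**Lemma 2.1** *Let $Y$ be a closed Riemannian manifold or orbifold with $Sec\geq0$ and $Ric>0$, and let $E\to Y$ be a Euclidean vector bundle of rank at least three with a metric connection. Let $g_\varepsilon$ be the connection metric on the sphere bundle $S(E)$ whose fibers are round of radius $\varepsilon$. Then there is a constant $C$ such that for all small $\varepsilon>0$,*

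$$Ric(g_\varepsilon)>0,\qquad Sec(g_\varepsilon)\geq-C\varepsilon,\qquad diam(g_\varepsilon)\leq C.$$

**Proof.** The diameter bound is clear. The fibers are totally geodesic, and with respect to $g_\varepsilon$ the O'Neill tensor and its horizontal derivatives are of size $O(\varepsilon)$. By O'Neill's formulas ([Bes], 9.28), the curvature tensor is

$$R_\varepsilon=R_Y+\varepsilon^{-2}R_1+B+O(\varepsilon).$$

Here $R_1$ is the tensor of constant curvature one on the vertical space. The only components of $B$ have two horizontal arguments $X,X'$ and two vertical arguments $U,U'$. They are universal multiples of $g_\varepsilon(\Omega(X,X')U,U')$, where $\Omega$ is the curvature of the connection.

This expression is skew in $X,X'$ and in $U,U'$. Hence $B$ does not contribute to the Ricci tensor, which is therefore positive for small $\varepsilon$. For the same reason, a plane with orthonormal basis $X+U$, $X'+U'$ has curvature at least

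$$\varepsilon^{-2}|U\wedge U'|^2-C_1|U\wedge U'|-C_1\varepsilon\ \geq\ -\tfrac14C_1^2\varepsilon^2-C_1\varepsilon$$

for some constant $C_1$. The computation is local, so it applies to orbifolds as well. ∎

Let $Y=S^2\times S^2$, and let $\sigma$ be the product of the reflections in the two equators. Its fixed point set is a torus $T$. Let $r(x,y)=(x,-y)$ be the reflection of $S^3\subset\mathbb R^3\times\mathbb R$, with fixed point set $S^2$.

**Lemma 2.2** *There is a smooth map $f:Y\to S^3$ with $f\circ\sigma=r\circ f$ whose restriction $T\to S^2$ has degree $\pm2$.*

**Proof.** Write $S^{a,b}$ for the one point compactification of $\mathbb R^a\oplus\mathbb R^b$ with the involution $Id\oplus(-Id)$. Then $Y=S^{1,1}\times S^{1,1}$. The projection to the smash product $S^{2,2}$ has degree $\pm1$ on the fixed point sets.

The Hopf map from the unit sphere of $\mathbb C^2$ to $\mathbb{CP}^1$ commutes with complex conjugation. It is thus an equivariant map $S^{1,2}\to S^{1,1}$, and on the fixed point sets it is the double cover $S^1\to\mathbb{RP}^1$. Its suspension is a map $S^{2,2}\to S^{2,1}=(S^3,r)$ of degree $\pm 2$ on the fixed point sets. Let $f$ be a smooth equivariant approximation of the composite $Y\to S^{2,2}\to S^{2,1}$. ∎

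For $(x,y)\in S^3$ we put

$$A(x,y):=\begin{pmatrix}x_3&x_1-ix_2\\ x_1+ix_2&-x_3\end{pmatrix}+iy\,Id .$$

The first summand is Hermitian with square $|x|^2Id$. Hence $A(x,y)$ is unitary, and $A(x,-y)=A(x,y)^{-1}$. It follows that

$$\tau(p,v):=\big(\sigma(p),\,A(f(p))\,v\big)\tag{1}$$

is a unitary involution of the trivial bundle $Y\times\mathbb C^2$. We denote its restriction to the sphere bundle $N:=S^2\times S^2\times S^3$ by the same letter.

**Proposition 2.3** *The involution $\tau$ of $N$ is maximal and preserves metrics $g_\varepsilon$ as in Lemma 2.1. Its fixed point set $F$ is the principal circle bundle over $T$ with Euler number $\pm2$.*

**Proof.** By averaging we obtain a $\tau$-invariant unitary connection on $Y\times\mathbb C^2$. Since $\sigma$ is an isometry of the product metric, the resulting metrics $g_\varepsilon$ are $\tau$-invariant.

A point $(p,v)$ is fixed iff $p\in T$ and $v$ lies in the $(+1)$-eigenspace of $A(f(p))$. The $(+1)$-eigenspaces of the matrices $A(x,0)$ form the Hopf line bundle over $S^2$, so Lemma 2.2 gives the description of $F$. In particular, $F$ is an orientable $3$-manifold with

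$$H_1(F;\mathbb Z)=\mathbb Z^2\oplus\mathbb Z_2.\tag{2}$$

Thus $b(F)=1+3+3+1=8=b(N)$. ∎

The nilmanifold $F$ has no metric of nonnegative curvature. We need to know that this is visible in its cohomology.

**Lemma 2.4** *No closed manifold $F'$ of nonnegative sectional curvature satisfies $H^*(F')\cong H^*(F)$ as algebras over the Steenrod algebra.*

**Proof.** Such an $F'$ is connected and three-dimensional. It is orientable, since $Sq^1:H^2\to H^3$ vanishes. The rank of the Bockstein $Sq^1:H^1\to H^2$ is the number of summands $\mathbb Z_2$ in the first integral homology group. So by (2), $\dim H^1(F')=3$, and $H_1(F';\mathbb Z)$ has exactly one summand $\mathbb Z_2$.

By [Ha], $F'$ is diffeomorphic to an isometric quotient of $S^3$, $S^2\times\mathbb R$ or $\mathbb R^3$. In the first case, the Sylow $2$-subgroup of $\pi_1(F')$ is cyclic or generalized quaternion, so that $\dim H^1(F')\leq2$. In the second case, $F'$ is $S^2\times S^1$ or $\mathbb{RP}^3\#\mathbb{RP}^3$, and again $\dim H^1(F')\leq2$. In the third case, $H_1(F';\mathbb Z)$ is one of

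$$\mathbb Z^3,\quad \mathbb Z\oplus\mathbb Z_2\oplus\mathbb Z_2,\quad \mathbb Z\oplus\mathbb Z_3,\quad \mathbb Z\oplus\mathbb Z_2,\quad \mathbb Z,\quad \mathbb Z_4\oplus\mathbb Z_4$$

([Wo], section 3.5). None of these groups satisfies both conditions. ∎

## 3 A tower of flat manifolds

The isometries

$$s_i(x_1,\ldots,x_k):=(x_1,\ldots,x_{i-1},\,x_i+1,\,-x_{i+1},\ldots,-x_k)$$

of $\mathbb R^k$ satisfy the relations of $\Gamma_k$. By these relations, every element of $\Gamma_k$ can be written as $s_1^{a_1}\cdots s_k^{a_k}$. If $a_i$ is the first nonzero exponent, then this element translates the coordinate $x_i$ by $a_i$. Thus the exponents are unique and the action is free. The translations $s_i^2$ generate a lattice of finite index, so

$$B_k:=\mathbb R^k/\Gamma_k$$

is a closed flat manifold. Forgetting $x_k$ makes $B_k$ a circle bundle over $B_{k-1}$. These manifolds are special real Bott manifolds, whose cohomology is well known (cf. [KM]). We derive the little that we need.

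Let $y_i\in H^1(B_k)=Hom(\Gamma_k,\mathbb Z_2)$ be given by $y_i(s_j)=\delta_{ij}$, and put

$$w:=y_1+\cdots+y_k,\qquad y_J:=\prod_{j\in J}y_j\quad\text{for } J\subset\{1,\ldots,k\}.$$

The elements $s_i$, $i\in I$, generate a subgroup $\Gamma_I\cong\Gamma_{|I|}$. We write $B_I\to B_k$ for the corresponding map from a copy of $B_{|I|}$. Under this map, $y_i$ restricts to zero if $i\notin I$, and to the corresponding class of $B_{|I|}$ if $i\in I$. In particular, $w$ restricts to $w$.

**Lemma 3.1** *The classes $y_J$ form a basis of $H^*(B_k)$, and $w^j=\sum_{|J|=j}y_J$. In particular, $w^j\neq0$ for $j\leq k$.*

**Proof.** Since $y_k$ is nonzero on the fiber of $B_k\to B_{k-1}$, the first claim follows by induction from the Leray-Hirsch theorem.

Under $\Gamma_k$, the functions $\cos\pi x_k$ and $\sin\pi x_k$ change sign according to the characters $y_k$ and $w$, respectively. They therefore define a nowhere vanishing section of the sum of the two associated real line bundles. Hence $y_kw=0$. Write $w=w'+y_k$, where $w'$ comes from $B_{k-1}$. Then $w^2=ww'$ and $(w')^k=0$, so by induction

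$$w^k=w\,(w')^{k-1}=y_k\,(w')^{k-1}=y_1\cdots y_k .$$

For $|J|=j$, the coefficient of $y_J$ in a class of degree $j$ is found by restricting the class to $B_J$. The formula for $w^j$ follows. ∎

**Proposition 3.2** *For all integers $n,q,l\geq1$ there is an $m\geq l$ with the following property. For any $q$ homogeneous classes in $H^*(B_m)$ of degree at most $n$, there is a set $I$ with $|I|=l$ such that each of these classes restricts on $B_I$ to zero or to a power of $w$.*

**Proof.** A class $\sum_{|J|=j}c_Jy_J$ colors the $j$-element subsets $J$ of $\{1,\ldots,m\}$ by $c_J\in\mathbb Z_2$. If $m$ is large enough, then $q$ applications of Ramsey's theorem [Ra] give a set $I$ with $|I|=l$ on which each of the $q$ colorings is constant. Now apply Lemma 3.1 to $B_I$. ∎

## 4 Holonomy representations

The next result will be applied to the isometry group of the compact factor of a universal cover. Its first step is a simple instance of the deformation to finite holonomy in [CG2] and [Wi].

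**Proposition 4.1** *Let $K$ be a compact Lie group with no subgroup isomorphic to $(\mathbb Z_2)^{r+1}$. Let $m\geq 1$ and $k\geq4^r+2^r(4r+4+m)$, and let $\rho:\Gamma_k\to K$ be a homomorphism. Then there are a monomorphism $\iota:\Gamma_m\to\Gamma_k$ with $w\circ\iota=w$ and an element $t\in K$ with $t^2=1$ such that $\rho\circ\iota$ is joined by a path of homomorphisms to $\gamma\mapsto t^{w(\gamma)}$.*

**Proof.** Let $t_j:=\rho(s_j)$. We proceed in several steps.

*Step 1: Reduction to elements whose orders are powers of two.*

Let $C_j$ be the closure of the group generated by $t_j$, and let the torus $T_j$ be its identity component. Choose an odd integer $a>0$ such that, for every $j$, the order of $t_j^a$ in $C_j/T_j$ is a power of two. Since $T_j$ is divisible, the coset $t_j^aT_j$ contains an element $u_j$ whose order is a power of two.

For $i<j$, conjugation by $t_i$ inverts every element of $C_j$. Hence each element of $C_i$ either centralizes or inverts $C_j$, and the connected group $T_i$ centralizes it. It follows that *every* choice of elements in the cosets $t_j^aT_j$ satisfies the relations of $\Gamma_k$.

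The assignment $s_j\mapsto s_j^a$ defines a monomorphism $\iota_a:\Gamma_k\to\Gamma_k$ which preserves $w$. Since the cosets are connected, $\rho\circ\iota_a$ is joined by a path of homomorphisms to the one given by $s_j\mapsto u_j$.

*Step 2: We have $u_j^4=1$ for all but at most $4^r$ indices.*

For $i<j$ the element $u_i^2$ commutes with $u_j$. So the squares $u_j^2$ generate a finite abelian $2$-group $Q$, whose rank is at most $r$. Whenever $u_j^4\neq1$, choose a power $b_j$ of $u_j^2$ of order four. If $i<j$ are two such indices, then conjugation by $u_i$ fixes $b_i$ and inverts $b_j$, whence $b_i\neq b_j$. But $Q$ has at most $4^r$ elements of order four.

For each of the at most $2^r$ elements $z\in Q$ with $z^2=1$, we put $J_z:=\{j\mid u_j^2=z\}$. Then $z$ commutes with all $u_j$, $j\in J_z$, and

$$u_iu_j=z\,u_ju_i\qquad\text{for distinct } i,j\in J_z.\tag{3}$$

*Step 3: If $z\neq1$, then $|J_z|<4r+4$.*

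Otherwise, choose $r+1$ disjoint quadruples in $J_z$, and let $v_l$ be the product of the $u_j$ over the $l$-th quadruple. By (3), the $v_l$ commute with each other, and $v_l^2=z^6z^4=1$. If $j$ belongs to the $l$-th quadruple, then conjugation by $u_j$ sends $v_l$ to $zv_l$ and fixes the other $v_{l'}$. So no nonempty product of distinct $v_l$ is trivial. Thus the $v_l$ generate $(\mathbb Z_2)^{r+1}$, which is a contradiction.

*Step 4: Conclusion.*

By steps 2 and 3, we have $|J_1|\geq2^rm$. By (3), the elements $u_j$, $j\in J_1$, generate an elementary abelian $2$-group, which has at most $2^r$ elements. Hence there is a set $I\subset J_1$ with $|I|=m$ on which $u_j$ has a constant value $t$. Let $\iota$ be the restriction of $\iota_a$ to $\Gamma_I\cong\Gamma_m$. ∎

The hypothesis on $K$ will be supplied by the following theorem of Mann and Su.

**Theorem 4.2** *[MS] For all $n$ and $b$ there is an integer $r=r(n,b)$ such that $(\mathbb Z_2)^{r+1}$ does not act effectively on any closed connected $n$-manifold $N$ with $b(N)=b$.*

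## 5 The cohomology of the fixed point set

Let $\tau$ be a diffeomorphism of a closed manifold $N$ with $\tau^2=Id$. We consider the Borel fibration

$$N\longrightarrow N\times_{\mathbb Z_2}S^\infty\longrightarrow\mathbb{RP}^\infty$$

and denote the cohomology of its total space by $H^*_\tau(N)$. This is an algebra over $H^*(\mathbb{RP}^\infty)=\mathbb Z_2[w]$. We recall two facts from Smith theory ([Br], Chapter VII). First, $\tau$ is maximal iff the restriction $H^*_\tau(N)\to H^*(N)$ is surjective. Second, restriction to the fixed point set induces an isomorphism

$$w^{-1}H^*_\tau(N)\cong H^*(N^\tau)[w,w^{-1}].\tag{4}$$

The following is the simplest case of a theorem of Dwyer and Wilkerson. We include the short argument.

**Lemma 5.1** *[DW] The $\mathbb Z_2[w]$-algebra $H^*_\tau(N)$ with its Steenrod squares determines the algebra $H^*(N^\tau)$ with its Steenrod squares.*

**Proof.** The Steenrod squares extend to both sides of (4) by the Cartan formula and the rule $Sq(w^j)=w^j(1+w)^j$, $j\in\mathbb Z$. Let $x=\sum_jw^jx_j$ be homogeneous, where $x_j\in H^*(N^\tau)$. Then

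$$Sq(x)=\sum_jw^j(1+w)^jSq(x_j).$$

If no negative exponent occurs in $x$, this is a finite sum. Otherwise, let $j$ be the largest negative exponent with $x_j\neq0$. The part of $Sq(x)$ with coefficients in $H^{\deg x_j}(N^\tau)$ is then the infinite series $w^j(1+w)^jx_j$ plus a polynomial.

Thus $H^*(N^\tau)[w]$ is spanned by those homogeneous elements of $w^{-1}H^*_\tau(N)$ which are annihilated by all but finitely many $Sq^i$. Its quotient by the ideal $(w)$ is $H^*(N^\tau)$. ∎

Let $E_m(N,\tau):=(N\times\mathbb R^m)/\Gamma_m$, where $\gamma\in\Gamma_m$ acts on $N$ by $\tau^{w(\gamma)}$. This bundle over $B_m$ is the pullback of the Borel fibration under the map $B_m\to\mathbb{RP}^\infty$ classifying $w$. In particular, our two uses of the letter $w$ are compatible.

**Proposition 5.2** *For all $n,b\geq1$ there is an $m=m(n,b)$ with the following property. Let $N$ and $N'$ be closed connected $n$-manifolds with $b(N)=b$. Let $\tau$ be a maximal involution of $N$, and let $t$ be a diffeomorphism of $N'$ with $t^2=Id$. Suppose that there is a map*

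$$\varphi:E_m(N,\tau)\longrightarrow E_m(N',t)$$

*over $B_m$ which is a homotopy equivalence on each fiber. Then $H^*(N^\tau)\cong H^*((N')^t)$ as algebras over the Steenrod algebra.*

**Proof.** Choose $m$ as in Proposition 3.2 with $q=b^2$ and $l=2n$. We abbreviate the two bundles by $E$ and $E'$, and denote the natural maps by $p^*:H^*_\tau(N)\to H^*(E)$ and $p'^*:H^*_t(N')\to H^*(E')$. Note that $\varphi^*:H^*(E')\to H^*(E)$ is an isomorphism.

*Step 1: The restriction $H^*_t(N')\to H^*(N')$ is surjective.*

Since $\tau$ is maximal, $H^*(E)\to H^*(N)$ is surjective, and hence so is $H^*(E')\to H^*(N')$. Thus $t$ acts trivially on $H^*(N')$, and the Serre spectral sequence of $E'\to B_m$ collapses.

Suppose that the spectral sequence of the Borel fibration of $t$ does not collapse, and let $d_j$ be its first nonzero differential. By multiplicativity, $d_jx=w^j\otimes x'\neq0$ for some $x,x'\in H^*(N')$, and so $j\leq n+1\leq m$. By Lemma 3.1, the image of $w^j\otimes x'$ in $H^j(B_m)\otimes H^*(N')$ is nonzero. By naturality, this contradicts the collapse for $E'$.

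*Step 2: Construction of a $\mathbb Z_2[w]$-linear isomorphism $\Phi:H^*_t(N')\to H^*_\tau(N)$.*

Choose a homogeneous basis of $H^*(N')$ and lift it to classes $e'_1,\ldots,e'_b\in H^*_t(N')$. Pull the same basis back to $N$ by the restriction of $\varphi$ to one fiber, and lift the result to classes $e_1,\ldots,e_b\in H^*_\tau(N)$. Let $n_i:=\deg e_i=\deg e_i'\leq n$.

By the Leray-Hirsch theorem, the $e_i$ and the $e_i'$ are bases over $\mathbb Z_2[w]$, and the $p^*e_i$ are a basis of $H^*(E)$ over $H^*(B_m)$. Hence

$$\varphi^*p'^*e'_i=\sum_jc_{ij}\,p^*e_j,\qquad c_{ij}\in H^{n_i-n_j}(B_m),$$

where $c_{ij}=\delta_{ij}$ if $n_i\leq n_j$. By Proposition 3.2, there is a set $I$ with $|I|=2n$ such that

$$c_{ij}|_{B_I}=\epsilon_{ij}\,w^{n_i-n_j},\qquad\epsilon_{ij}\in\mathbb Z_2,$$

whenever $n_j\leq n_i$. We define the $\mathbb Z_2[w]$-linear map $\Phi$ by

$$\Phi(e'_i):=\sum_{n_j\leq n_i}\epsilon_{ij}\,w^{n_i-n_j}e_j .$$

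Its matrix is unitriangular, so $\Phi$ is bijective. Denoting the pullbacks to $B_I$ by a subscript, we have

$$p_I^*\circ\Phi=\varphi_I^*\circ p_I'^*.\tag{5}$$

*Step 3: $\Phi$ preserves products and Steenrod squares.*

The classes $p_I^*e_j$ are a basis of $H^*(E_I)$ over $H^*(B_I)$, and $w^j\neq0$ on $B_I$ for $j\leq2n$. Therefore $p_I^*$ is injective in degrees at most $2n$. The right hand side of (5) preserves products and Steenrod squares. Thus

$$\Phi(e'_ie'_j)=\Phi(e'_i)\Phi(e'_j)\qquad\text{and}\qquad\Phi(Sq^ae'_i)=Sq^a\Phi(e'_i).$$

Indeed, the first identity lies in degree at most $2n$. So does the second if $a\leq n_i$, and for $a>n_i$ both of its sides vanish. The general case follows from $\mathbb Z_2[w]$-linearity and the Cartan formula.

The assertion is now a consequence of Lemma 5.1. ∎

**Proof of Theorem B.** We may assume that $n:=\dim N\geq1$. Let $b:=b(N)$, take $r=r(n,b)$ from Theorem 4.2 and $m=m(n,b)$ from Proposition 5.2, and let

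$$k\geq4^r+2^r(4r+4+m).$$

Let $h$ be a homotopy equivalence from $M=(N\times\mathbb R^d)/\Pi$ to a closed manifold $M'$ with $Sec\geq0$. We use it to identify $\pi_1(M')$ with $\Pi$.

By [CG1], the universal cover of $M'$ is isometric to $N'\times\mathbb R^{d'}$, where $N'$ is closed, simply connected and nonnegatively curved. The deck transformations respect this splitting, and their first components define a homomorphism

$$\rho:\Pi\longrightarrow K:=Isom(N').$$

Let $\psi:N\times\mathbb R^d\to N'$ be the first component of a $\Pi$-equivariant lift of $h$. Then

$$\psi(\tau^{w(\gamma)}x,\gamma y)=\rho(\gamma)\,\psi(x,y),$$

and each $\psi(\cdot,y):N\to N'$ is a homotopy equivalence. In particular, $\dim N'=n$ and $b(N')=b$, so the compact Lie group $K$ contains no $(\mathbb Z_2)^{r+1}$. Moreover, $(x,y)\mapsto(\psi(x,y),y)$ induces a map

$$(N\times\mathbb R^d)/\Pi\longrightarrow(N'\times\mathbb R^d)/\Pi\tag{6}$$

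of bundles over $\mathbb R^d/\Pi$ which is a homotopy equivalence on each fiber. Here $\Pi$ acts on $N'$ through $\rho$.

We apply Proposition 4.1 to the restriction of $\rho$ to $\Gamma_k\subset\Pi$. This gives a monomorphism $\iota:\Gamma_m\to\Pi$ and an isometry $t$ of $N'$ with $t^2=Id$. Pull (6) back along a map $B_m\to\mathbb R^d/\Pi$ which induces $\iota$. Since $w\circ\iota=w$, the source becomes $E_m(N,\tau)$. The target becomes the flat $N'$-bundle with holonomy $\rho\circ\iota$. The path of homomorphisms in Proposition 4.1 defines a bundle over $B_m\times[0,1]$, so the target is isomorphic to $E_m(N',t)$.

By Proposition 5.2, $H^*(N^\tau)\cong H^*((N')^t)$ as algebras over the Steenrod algebra. This isomorphism matches the primitive idempotents in degree zero, and hence the cohomology algebras of the components. Finally, $t$ is an isometry, so the components of $(N')^t$ are closed totally geodesic submanifolds of $N'$. They therefore have nonnegative sectional curvature. ∎

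**Remark 5.3** The constant $k$ is effective, but it involves iterated Ramsey numbers and is very large. We have not tried to find the smallest dimension in which Theorem A holds.

## 6 Quotients without nonnegative curvature

**Proof of Theorem A.** Let $(N,\tau)$ be as in Proposition 2.3, and let $k$ be any integer which is large enough for Theorem B. We extend the action of $\Gamma_k$ on $\mathbb R^k$ to $\mathbb R^k\times\mathbb R$ by letting each element multiply the last coordinate by the determinant of its linear part. Together with the integral translations of the last coordinate, this generates a group $\Pi=\mathbb Z\rtimes\Gamma_k$, and $\mathbb R^{k+1}/\Pi$ is a closed orientable flat manifold. We extend $w$ to $\Pi$ through the projection to $\Gamma_k$, so that $(\Pi,w)$ has depth at least $k$. Put

$$M:=(N\times\mathbb R^{k+1})/\Pi .$$

This manifold has dimension $k+8$. It is orientable, because $\tau$ preserves the orientation of $N$.

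The product of the $\tau$-invariant metric $g_\varepsilon$ with the Euclidean metric descends to $M$. It has nonnegative Ricci curvature, positive scalar curvature and $Sec\geq-C\varepsilon$, and its diameter is bounded independently of $\varepsilon$. This proves the first assertion.

The double cover of $M$ which corresponds to $\ker w$ is $N\times(\mathbb R^{k+1}/\ker w)$, which proves the second. The third follows from Theorem B, Proposition 2.3 and Lemma 2.4. ∎

**Proof of Theorem C.** With $\Pi$ as above and the bundle involution (1), consider

$$\xi:=(Y\times\mathbb C^2\times\mathbb R^{k+1})/\Pi\ \longrightarrow\ (Y\times\mathbb R^{k+1})/\Pi .$$

The base is locally isometric to $S^2\times S^2\times\mathbb R^{k+1}$. The bundle is trivial over the double cover given by $\ker w$, and its sphere bundle is the manifold $M$ of Theorem A.

Suppose that the total space has a complete metric with $Sec\geq0$. By [CG2] it is diffeomorphic to the normal bundle $\nu$ of a soul, and by [GW] the sphere bundle $S(\nu)$ admits nonnegative sectional curvature.

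Choose nested sets $U_1\supset V_1\supset U_2\supset V_2$, where the $U_i$ are complements of disc bundles of $\xi$ and the $V_i$ are complements of disc bundles of $\nu$. The inclusions $U_2\subset U_1$ and $V_2\subset V_1$ are homotopy equivalences, and hence so is $U_2\subset V_1$. Thus $M$ is homotopy equivalent to $S(\nu)$, contradicting Theorem A. ∎

**Proof of Theorem D.** Let $\lambda\in S^1$ act on each factor of $Y':=S^3\times S^3\subset\mathbb C^2\times\mathbb C^2$ by $(z_1,z_2)\mapsto(z_1,\lambda z_2)$. All $\lambda\neq1$ have the same fixed point set, a torus $T'$. The tangent representation at a point of $T'$ is $V=\mathbb C^3$ with weights $0,1,1$. We identify a small invariant ball around this point with the unit ball of $V$.

Take the trivial bundle with fiber $\Lambda^{even}V$ over the ball and the trivial bundle with fiber $\Lambda^{odd}V$ over its complement. Glue them along the unit sphere of $V$ by Clifford multiplication, which at the point $v$ is the unitary map $\alpha\mapsto v\wedge\alpha-\imath_v\alpha$. The result is an $S^1$-equivariant Hermitian bundle $E\to Y'$ of complex rank four. Over $T'$ its weights are $0$, $1$ and $2$. The summand of weight $0$ is the line bundle with clutching function $v\mapsto v$ on the unit circle, so it has degree $\pm1$. Hence the fixed point set of $\mathbb Z_3\subset S^1$ in $S(E)$ is the circle bundle $F_1\to T'$ with Euler number $\pm1$.

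Let $S^1$ act on a third copy of $S^3$ with weights $1$ and $3$, and put

$$X:=(S(E)\times S^3)/S^1,\qquad Z:=(Y'\times S^3)/S^1 .$$

Both actions are almost free. Thus $X$ is a closed $15$-dimensional orbifold, and it is the sphere bundle of an orbifold vector bundle over $Z$. Since $S(E)\times S^3$ is simply connected and $S^1$ is connected, the orbifold fundamental group of $X$ is trivial. The only nontrivial isotropy group is $\mathbb Z_3$, and the singular set of $X$ is $F_1$.

The product of the round metrics induces a metric on $Z$ with $Sec\geq0$. Its Ricci curvature is positive. Indeed, a nonzero horizontal vector $u$ has a nonzero component $u_j$ in one of the three factors. The vectors tangent to this factor and orthogonal to $u_j$ form a plane, and this plane contains a nonzero horizontal vector $u'$ because the horizontal space has codimension one. The plane spanned by $u$ and $u'$ has positive curvature in the product, and hence in $Z$ by O'Neill's formula. So by Lemma 2.1, $X$ has metrics of positive Ricci and almost nonnegative sectional curvature.

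For any orbifold metric on $X$, the singular set is locally the fixed point set of an isometry of a chart, and thus is totally geodesic. A metric with $Sec\geq0$ on $X$ would therefore induce one on $F_1$. This is impossible by [CG1], since $\pi_1(F_1)$ is the integral Heisenberg group, which has no abelian subgroup of finite index. ∎
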